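# The Frobenius–Schur indicators of finite reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Frobenius–Schur indicator of every irreducible character of every connected reductive group over a finite field, with no restriction on the type, the centre or the field. The main theorem is a Jordan decomposition for indicators. The indicator of the character labelled $(s,\psi)$ is a central sign times the average of $\psi(g^2)$ over the elements $g$ of the dual group that invert $s$. We evaluate this average explicitly. Consequences include closed formulas for the unitary and special unitary groups.

## 1. Introduction

Gill and Singh [GS] classified the real and strongly real classes of the finite linear groups. They ended by asking about the real representations of other groups of Lie type, and about how the division into orthogonal and symplectic representations is reflected in conjugacy. This division is recorded by the indicator $\nu(\chi)=|\Gamma|^{-1}\sum_{g\in\Gamma}\chi(g^2)$. It is $1$, $-1$ or $0$ according as $\chi$ is orthogonal, symplectic or not real.

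**Previous results.** All indicators were known for:

- $GL_n(q)$ and $SL_n(q)$ [Oh77, Go81, Tu01];
- symplectic, orthogonal and special orthogonal groups ([Go85] for odd $q$, [Vi17, Vi18] for even $q$), and some related similitude groups;
- the exceptional groups of small rank, including the Suzuki and Ree groups, and $F_4(q)$, $E_7(q)_{\rm ad}$, $E_8(q)$, by counting involutions (see [TV]).

For general groups, indicators were known for unipotent characters [Oh96, Lu02, Ge03]. When the centre is connected, they were known for regular and semisimple characters [Pr98, Vi10], and the real characters had been parametrised [SV15]. To my knowledge the general problem was open already for $U_n(q)$; see [SV09] for partial results.

### Setting

A *pair* $(G,D)$ is an algebraic group $\hat G=G\sqcup D$ defined over $\mathbb F_q$, with Frobenius $F$, reductive identity component $G$, and one other component $D$. Let $p$ be the characteristic and $G'=[G,G]$. For a linear character $\lambda$ of $\hat G^F$ trivial on $G'^F$, and a class function $f$ on $G^F$, put
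$$\nu_{D,\lambda}(f)=\frac1{|G^F|}\sum_{g\in D^F}\lambda(g)f(g^2).$$
We omit $\lambda$ when it is trivial. The *trivial pair* $\hat G=G\times C_2$ gives the usual indicator $\nu$, and for it we omit $D$.

Suppose $Z(G)$ is connected. Fix an $F$-stable pinning $(B_0,T_0,(u_\alpha))$, and let $\sigma$ be the symmetry of the based root datum induced by $D$. Consider the $h\in D$ that normalise $B_0$ and $T_0$ and satisfy
$$h\,u_\alpha(c)\,h^{-1}=u_{\sigma\alpha}(-c)\qquad(\alpha\text{ simple}).$$
They form an $F$-stable coset of $Z(G)$. Fix such an $h\in D^F$; then $h^2\in Z(G)^F$. For the trivial pair this is the element used by Prasad [Pr98].

Let $G^*$ be the dual group, $\sigma^*$ the pinned automorphism dual to $\sigma$, and $D^*=G^*\sigma^*\subset G^*\rtimes C_2$. The character $\lambda|_{G^F}$ corresponds to a $\sigma^*$-fixed element $z\in Z(G^*)^F$.

The irreducible characters of $G^F$ are the $\chi_{s,\psi}$, where $s\in G^{*F}$ is semisimple, $H=C_{G^*}(s)$, and $\psi$ is a unipotent character of $H^F$. We use the normalisation of Digne and Michel [DM90, Theorem 7.1]. Let $\omega_s$ be the central character of $\chi_{s,\psi}$, and put
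$$E=\{g\in D^*: gsg^{-1}=(zs)^{-1}\}.$$
Either $E$ is empty or $(H,E)$ is a pair. For the trivial pair and $\lambda=1$, the set $E^F$ consists of the reversing elements of $s$ in the sense of [GS].

We use the following hypothesis, which is automatic for the trivial pair.

$(*)$ $D$ normalises each simple factor of $G$ that is not of type $A$.

### Results

**Theorem A.** *Suppose $Z(G)$ is connected and $(*)$ holds. Then*
$$\nu_{D,\lambda}(\chi_{s,\psi})=\lambda(h)\,\omega_s(h^2)\,\nu_E(\psi),$$
*where the right side is $0$ if $E=\emptyset$.*

To evaluate $\nu_E(\psi)$, let $\tau$ be the pinned automorphism of $H_{\rm ad}$ in the outer class of $E$. Choose one simple factor $K$ of $H_{\rm ad}$ in each $\langle F,\tau\rangle$-orbit. If the $F$-orbit of $K$ has length $d$, then $\psi$ has a component $\psi_K$, a unipotent character of $K^{F^d}$. Define $\kappa(\psi)$ as the product of the following signs.

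| Case | Action of $\tau$ | Sign |
|---|---|---|
| I | trivial on $K$ | $\delta(\psi_K)$ |
| II | a nontrivial graph automorphism of $K$ | $1$ |
| III | $\tau K$ is outside the $F$-orbit of $K$ | $1$ |
| IV | $\tau K\ne K$ is in the $F$-orbit of $K$ | $\mathrm{fr}(\psi_K)$ |

Here $\delta(\psi_K)=(-1)^r$, where $r$ is the relative semisimple rank of the Levi subgroup in the cuspidal support of $\psi_K$.

In case IV we shall see that $K^{F^d}$ is split and classical. The sign $\mathrm{fr}$ is Lusztig's Frobenius eigenvalue. It is $1$ in type $A$. For a symbol of defect $k$ it is $(-1)^{(k^2-1)/8}$ in types $B,C$, and $(-1)^{k/4}$ in type $D$. Thus $\kappa$ is constant on Harish-Chandra series.

**Theorem B.** *In the situation of Theorem A, with $E\neq\emptyset$, we have $\nu_E(\psi)=\kappa(\psi)$ if $\psi^\tau=\bar\psi$, and $\nu_E(\psi)=0$ otherwise.*

The twist by $\lambda$ lets us treat arbitrary centres.

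**Theorem C.** *Let $G$ be any connected reductive group and $G\subset\tilde G$ a regular embedding. Let $\chi\in\mathrm{Irr}(G^F)$ lie under $\tilde\chi\in\mathrm{Irr}(\tilde G^F)$, and put*
$$\Lambda=\{\lambda\in\mathrm{Irr}(\tilde G^F/G^F):\lambda\tilde\chi=\overline{\tilde\chi}\}.$$
*If $\Lambda=\emptyset$ then $\nu(\chi)=0$. Otherwise $\nu(\chi)$ is the average of the signs $\nu_\lambda(\tilde\chi)$, $\lambda\in\Lambda$, which are given by Theorems A and B. In particular, $\chi$ is real exactly when $\Lambda\neq\emptyset$ and these signs all agree.*

The proof first computes the indicators of Deligne–Lusztig characters (§§3–4), and then passes to irreducible characters by positivity (§6). Section 7 gives explicit consequences.

## 2. Preliminaries

### Quoted results

Write $\varepsilon_G=(-1)^{\mathbb F_q\text{-rank of }G}$. A *split Levi* is an $F$-stable Levi subgroup of an $F$-stable parabolic subgroup. A class function is *uniform* if it is a linear combination of Deligne–Lusztig characters. We use standard Deligne–Lusztig theory as in [DL76, GM20].

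Let $G_e$ be the product of the simple factors of $G$ that are of exceptional type or are twisted by triality. Let $G_c$ be the product of the others. For $Z(G)$ connected, extend $\psi\mapsto\chi_{s,\psi}$ linearly. We need three properties.

**(J1)** If $(T,\theta)$ is dual to $(T^*,s)$, then $R_T^G\theta=\varepsilon_G\varepsilon_H\,\chi_{s,R^H_{T^*}1}$ [Lu84, 4.23].

**(J2)** The parametrisation is equivariant for automorphisms [CS13, Theorem 3.1]. Moreover $\lambda\chi_{s,\psi}=\chi_{zs,\psi}$ [DM90] and $\overline{\chi_{s,\psi}}=\chi_{s^{-1},\bar\psi}$ [SV15].

**(J3)** If $L\supset G_e$ is a split Levi and $s\in L^{*F}$, then $R_L^G\chi^L_{s,\psi}=\chi_{s,R^H_{H\cap L^*}\psi}$.

For $G_e=1$, (J3) is contained in [GM20, Theorem 4.7.2]. The stated form follows because the Digne–Michel bijections respect direct products, linear twists and quotients by central tori. Indeed, let $G_1$ be the product of regular embeddings of the simply connected covers of the $F$-simple factors of $G$. Both $G$ and $G_1$ are quotients of $G\times_{G_{\rm ad}}G_1$ by central tori. Each Lusztig series of this fibre product is a linear twist of one inflated from $G_1$.

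We also need three facts about unipotent characters.

**(U1)** They correspond bijectively, by pull-back, to those of the adjoint group. In classical types they are real. For a simple algebraic group they are fixed by field automorphisms, and by algebraic graph automorphisms outside type $D_{2m}$. They restrict irreducibly to the associated finite simple group $S$ and extend to their stabilisers in $\mathrm{Aut}(S)$. See [GM20, §4.5] and [Ma08].

**(U2)** A real unipotent character has $\nu(\psi)=\delta(\psi)$. This restates the results of [Oh96, Lu02, Ge03]; see also [GM13]. For simple groups the value is $-1$ in exactly two situations: in type ${}^2A$ when the 2-core of the labelling partition has size $k$ with $\lfloor k/2\rfloor$ odd, and for the two characters of ${}^2E_6$ with cuspidal support of type ${}^2A_5$.

**(U3)** For a split classical group over $\mathbb F_q$, each unipotent $\psi$ has multiplicity one in some intersection cohomology group $IH^j(\bar X_w)$ of the closure of a Deligne–Lusztig variety [Lu02, §1]. Frobenius acts on this constituent by $\mathrm{fr}(\psi)q^{j/2}$ [Lu84, Chapters 3 and 11].

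### Two elementary lemmas

Let $\hat\Gamma=\Gamma\sqcup\Delta$ be a finite group with $[\hat\Gamma:\Gamma]=2$. Let $a\in\Delta$, let $\lambda$ be a linear character of $\hat\Gamma$, and define $\nu_{\Delta,\lambda}$ as above.

If the $\Gamma$-module $V$ has character $\chi$, the tensor-induced $\hat\Gamma$-module $V\otimes aV$ has trace $\chi(g^2)$ at $g\in\Delta$. Hence
$$\nu_{\Delta,\lambda}(\chi)=\mathrm{tr}\big(a,(V\otimes aV\otimes\lambda)^\Gamma\big).\tag{1}$$
For irreducible $\chi$ this is $\pm1$ if $\lambda\chi^a=\bar\chi$, and $0$ otherwise. If $a^2=1$ and $\lambda=1$, the sign is the symmetry sign of a nonzero bilinear form with $B(gv,aga^{-1}w)=B(v,w)$ [KM90].

**Lemma 2.1.** *Let $\hat\Gamma_1\to\hat\Gamma$ be a homomorphism respecting the two cosets. Suppose that $\chi_1\in\mathrm{Irr}(\Gamma_1)$ has multiplicity one in the pull-back of $\chi\in\mathrm{Irr}(\Gamma)$. If $\nu_{\Delta,\lambda}(\chi)$ and $\nu_{\Delta_1,\lambda}(\chi_1)$ are both nonzero, they are equal.*

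*Proof.* Take $a$ in the image of $\Delta_1$, and let $V_1\subset V$ afford $\chi_1$. A nonzero invariant tensor in (1) is an isomorphism $V^*\to aV\otimes\lambda$. It identifies the $\bar\chi_1$-isotypic parts, which are $V_1^*$ and $aV_1\otimes\lambda$. So its projection to the $\hat\Gamma_1$-summand $V_1\otimes aV_1\otimes\lambda$ is nonzero, and $a$ acts on both by the same scalar. ∎

This is the multiplicity-one principle of [Pr98].

**Lemma 2.2.** *Let $N$ be a connected normal subgroup of $\hat G$ and $L\supset N$ a split Levi of $G$. Let $\chi$ be a character of $L^F$ whose Harish-Chandra restriction to every proper split Levi of $L$ containing $N$ vanishes. Then*
$$\nu_{D,\lambda}(R_L^G\chi)=\sum_C\nu_{C,\lambda}(\chi),$$
*where $C$ runs over the $F$-stable cosets of $L$ in $N_D(L)$ with $C^2=L$.*

*Proof.* Let $P=LU$ be an $F$-stable parabolic subgroup, and let $V$ be the module induced from $P^F$. Then $V\otimes aV$ is a direct sum indexed by $G^F/P^F\times D^F/P^F$. So the invariants in (1) split over the double cosets $P^FnP^F\subset D^F$. Choose each $n$ to normalise a fixed maximally split torus of $L$.

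The group $(L\cap{}^nU)^F$ acts trivially on the second tensor factor. Also $L\cap{}^nL\supset N$. By hypothesis, the summand for $n$ therefore vanishes unless ${}^nL=L$. The remaining double cosets correspond bijectively to $N_D(L)^F/L^F$, and their summands are $(\chi\otimes n\chi\otimes\lambda)^{L^F}$.

An element of $D^F$ exchanges the summands for $n$ and $n^{-1}$. So only those with $n^2\in L$ contribute to the trace, and by (1) each contributes $\nu_{Ln,\lambda}(\chi)$. ∎

## 3. A sign identity

Let $T$ be an $F$-stable maximal torus of $G$, with roots $\Phi$ and cocharacter lattice $Y$. Let $\varphi$ be the permutation of $\Phi$ induced by $F$. Call a $\varphi$-orbit $O$ *symmetric* if $O=-O$. For $\Psi\subset\Phi$ stable under $\varphi$ and $-1$, put
$$e(\Psi)=(-1)^{\#\{\text{symmetric orbits in }\Psi\}}.$$
Counting sign changes around each orbit gives, for any positive system,
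$$e(\Psi)=(-1)^{\#\{\beta\in\Psi:\ \beta>0,\ \varphi^{-1}\beta<0\}}.\tag{2}$$
In particular $e(\Phi)=\varepsilon_G\varepsilon_T$.

Let $x$ be an automorphism of $\Phi$ with $x^2=1$ that commutes with $\varphi$ and preserves $\Psi$. Put $\Psi^{\pm x}=\{\beta\in\Psi:x\beta=\pm\beta\}$. The symmetric orbits moved by $x$ come in pairs. On any other symmetric orbit, $x$ is a rotation of order at most two, so it acts as $1$ or $-1$. Therefore
$$e(\Psi)=e(\Psi^x)\,e(\Psi^{-x}).\tag{3}$$

Fix an isomorphism $\mathbb Z_{(p)}/\mathbb Z\cong\overline{\mathbb F}_q^\times$. It gives a map $\exp:Y\otimes\mathbb Z_{(p)}\to T$. For $\theta\in\mathrm{Irr}(T^F)$ and $y\in Y$, put $\theta_Y(y)=\theta(\exp((F-1)^{-1}y))$. Define
$$\Phi_\theta=\{\beta\in\Phi:\theta_Y(\beta^\vee)=1\},$$
$$I(T,\theta)=\{x\in(N_D(T)/T)^F:\ x^2=1,\ \ \lambda\cdot\theta\cdot(\theta\circ x)=1\text{ on }T^F\}.$$
If $(T,\theta)$ is dual to $(T^*,s)$, then $\Phi_\theta$ is dual to the root system of $H$.

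**Proposition 3.1.** *Suppose $Z(G)$ is connected. If $n\in N_D(T)^F$ represents $x\in I(T,\theta)$, then*
$$\lambda(n)\theta(n^2)=\lambda(h)\theta(h^2)\,e(\Phi^x\setminus\Phi_\theta).$$

*Proof.* The left side does not depend on the representative $n$, so it suffices to compute it for one.

Let $W$ be the Weyl group of $T_0$. Let $n_\alpha$ and $\dot w$ be the Tits representatives of $s_\alpha$ and $w\in W$ defined by the pinning. Then $n_\alpha^2=\alpha^\vee(-1)$ and $hn_\alpha h^{-1}=n_{\sigma\alpha}^{-1}$. For $x=v\sigma\in W\sigma$ with $x^2=1$, put $\hat x=\dot vh$. Since $\sigma(v)=v^{-1}$, reversing a reduced word gives $h\dot vh^{-1}=\dot v^{-1}$. Hence
$$\hat x^2=h^2.$$

*Claim.* Let $x_0\in W\sigma$ satisfy $x_0^2=1$, let $w\in W$, and put $x=wx_0w^{-1}$. There is $y\in\mathbb Z\Phi^\vee$ with
$$\dot w\,\hat x_0\,\dot w^{-1}=y(-1)\,\hat x,\qquad (1+x)y=2\sum_{\beta\in\Phi^x,\ \beta>0,\ w^{-1}\beta<0}\beta^\vee.\tag{4}$$

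First let $w=s_\alpha$ be simple and write $x_0=v\sigma$. Then $n_\alpha\hat x_0n_\alpha^{-1}=n_\alpha\dot v\,n_{\sigma\alpha}h$. There are three cases.

- If $x=x_0$, that is, $x\alpha=\pm\alpha$, then $n_\alpha\dot v=\dot vn_{\sigma\alpha}$. Take $y=\alpha^\vee$.
- If $\ell(x)=\ell(x_0)+2$, take $y=0$.
- If $\ell(x)=\ell(x_0)-2$, the previous case gives $n_\alpha\hat x_0n_\alpha^{-1}=\alpha^\vee(-1)\,\hat x\,\alpha^\vee(-1)$. Take $y=\alpha^\vee-x\alpha^\vee$.

In each case (4) holds. In general write $w=s_\alpha w'$ with $\ell(w)=\ell(w')+1$. Let $y'$ work for $(w',x_0)$ and $y_\alpha$ for $(s_\alpha,w'x_0w'^{-1})$. Then $y=s_\alpha y'+y_\alpha$ works for $(w,x_0)$, because
$$\{\beta>0:w^{-1}\beta<0\}=\{\alpha\}\sqcup s_\alpha\{\beta>0:w'^{-1}\beta<0\}.$$
This proves the claim.

Conjugating by an element of $G'$, identify $(T,F)$ with $(T_0,F')$, where $F'=\mathrm{Ad}(\dot w)\circ F$. Let $x\in I(T,\theta)$, and apply the claim to $x_0=F(x)$. Since $F(\hat x)=\hat x_0$, we get $F'(\hat x)=y(-1)\hat x$. For $\beta\in\Phi^x$ we have $\theta_Y(\beta^\vee)^2=1$, because $\lambda$ is trivial on $G'^F$.

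If $p=2$, take $n=\hat x$. As $\theta$ has odd order, $\Phi^x\subset\Phi_\theta$, and the identity follows.

If $p$ is odd, put $t=\exp((F'-1)^{-1}y/2)\in G'$. Then $F'(t)=t\,y(-1)$, so $n=t\hat x$ is $F'$-fixed. It lies in $G'h$, so $\lambda(n)=\lambda(h)$. Moreover
$$n^2=t\,x(t)\,h^2=\exp\big((F'-1)^{-1}(1+x)y/2\big)\,h^2.$$
By (4), $\theta(n^2)/\theta(h^2)$ is the product of the signs $\theta_Y(\beta^\vee)$ over the $\beta\in\Phi^x$ with $\beta>0$ and $\varphi^{-1}\beta<0$. By (2) this product is $e(\Phi^x\setminus\Phi_\theta)$. ∎

## 4. Indicators of Deligne–Lusztig characters

**Theorem 4.1.** *For every pair $(G,D)$ and all $\lambda,T,\theta$,*
$$\nu_{D,\lambda}(R_T^G\theta)=\frac1{|T^F|}\sum_{n\in N_D(T)^F,\ n^2\in T}e(\Phi^{-n})\,\lambda(n)\,\theta(n^2).\tag{5}$$

Summing over each coset of $T^F$, we can write the right side as
$$\sum_{x\in I(T,\theta)}e(\Phi^{-x})\,\lambda(n_x)\,\theta(n_x^2),\tag{6}$$
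where $n_x\in N_D(T)^F$ represents $x$.

For the trivial pair and $\lambda=\theta=1$, this is the identity of [LV12, GM13], established there by explicit decomposition. For odd $q$ it is closely related to Lusztig's formula for symmetric spaces [Lu90b]. Our induction is modelled on the proof of the orthogonality relations in [DL76].

*Proof.* We use induction on $|\Phi|$, for all pairs and all $q$ at once.

*Step 1: reduction to connected centre.* Both sides of (5) make sense for any function $\lambda$ on $D^F/G'^F$. They are linear in $\lambda$ and unchanged when $\lambda$ is conjugated by $T^F$. The group $T^F$ maps onto $G^F/G'^F$, which is abelian of index two in $\hat G^F/G'^F$. The nonlinear irreducible characters of the latter group vanish outside this subgroup. So the $T^F$-invariant functions on $D^F/G'^F$ are spanned by linear characters. Thus (5) for all characters $\lambda$ is equivalent to (5) for all functions $\lambda$.

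Let $S$ be the abstract maximal torus of $G$, on which $\hat G$ acts through $\hat G/G$. The quotient of $S\rtimes\hat G$ by the antidiagonal copy of $Z(G)$ is a pair $(\tilde G,\tilde D)$, and $G\subset\tilde G$ is a regular embedding. Extend $\lambda$ by zero, and extend $\theta$ to a character $\tilde\theta$ of $\tilde T^F$, where $\tilde T=TS$. Then $R^{\tilde G}_{\tilde T}\tilde\theta$ restricts to $R_T^G\theta$, and $[\tilde G^F:G^F]=[\tilde T^F:T^F]$. So (5) for $\tilde G$ gives (5) for $G$. From now on $Z=Z(G)$ is connected.

*Step 2: localisation.* For $t\in T^F$ put $G_t=C_G(t)^\circ$. Write $g_{ss}$ and $g_u$ for the Jordan components of $g$, and $Q$ for Green functions. By the character formula [DL76, 4.2], the two sides of (5) are $\sum_t\theta(t)a(t)$ and $\sum_t\theta(t)b(t)$, where
$$a(t)=\frac1{|G_t^F|}\sum_{g\in D^F,\ (g^2)_{ss}=t}\lambda(g)\,Q_T^{G_t}((g^2)_u),$$
$$b(t)=\frac1{|T^F|}\sum_{n\in N_D(T)^F,\ n^2=t}e(\Phi^{-n})\lambda(n).$$
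So (5) for all $\theta$ is equivalent to $a=b$.

Each $g$ or $n$ in these sums centralises $t$ and has its square in $G_t$. Both sums therefore split over the $F$-stable cosets $D_t$ of $G_t$ in $C_D(t)$ with $D_t^2=G_t$.

If $n\beta=-\beta$, then $n$ acts on the rank-one subgroup of $\beta$ as an involution in $PGL_2$, so $\beta(n^2)=1$. Hence $\Phi^{-n}$ consists of roots of $G_t$. The pieces of $a(t)$ and $b(t)$ are thus the corresponding quantities for the pairs $(G_t,D_t)$. By induction $a(t)=b(t)$ for $t\notin Z$. The difference between the two sides of (5) is therefore
$$\sum_{t\in Z^F}\theta(t)\,(a(t)-b(t)).\tag{7}$$

*Step 3: general position.* Let $\lambda$ be a character, and suppose that $\theta$ has trivial stabiliser in $(N_G(T)/T)^F$. Then $\rho=e(\Phi)R_T^G\theta$ is irreducible, and $\Phi_\theta=\emptyset$ [DL76, 5.16].

By the orthogonality relations, $\nu_{D,\lambda}(\rho)\ne0$ exactly when some $x\in(N_D(T)/T)^F$ satisfies $\lambda\cdot\theta\cdot(\theta\circ x)=1$. If there is no such $x$, both sides of (5) vanish. Otherwise $x$ is unique, and $x^2=1$ because $x^2$ fixes $\theta$. By Proposition 3.1 and (3), the sum (6) is then $e(\Phi)\lambda(h)\theta(h^2)$.

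Let $U_0$ be the unipotent radical of $B_0$. Let $\xi$ be the nondegenerate character of $U_0^F$ obtained by applying a nontrivial additive character of $\mathbb F_q$ to the sum of the simple root coordinates. Then $\xi^h=\xi^{-1}$. The Gelfand–Graev character has scalar product $\varepsilon_G\varepsilon_T$ with $R_T^G\theta$. So the character $\theta|_{Z^F}\otimes\xi$ of $Z^FU_0^F$ occurs once in $\rho$. Lemma 2.1, applied to $Z^FU_0^F\langle h\rangle$, gives $\nu_{D,\lambda}(\rho)=\lambda(h)\theta(h^2)$. So (5) holds for this $\theta$.

*Step 4: large fields.* Replace $F$ by $F^m$, and let $r=\dim T/Z$. A character of $Z^{F^m}$ has at least $(q^m-1)^r$ extensions to $T^{F^m}$. At most $|((T/Z)^w)^{F^m}|=O(q^{m(r-1)})$ of them are fixed by a given element $w\neq1$ of $(N_G(T)/T)^{F^m}$.

So for large $m$, every character of $Z^{F^m}$ has an extension in general position. Since (7) depends only on the restriction of $\theta$ to the centre, Step 3 gives $a=b$ over $\mathbb F_{q^m}$ for all large $m$. By Step 1 this holds for all functions $\lambda$.

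*Step 5: descent.* Fix $t\in Z^F$. By linearity we may take $\lambda$ to be the characteristic function of an $F$-stable coset $D_0\subset D$ of $G'$. Let $a_m,b_m$ be the values of $a(t),b(t)$ for $F^m$ and the same $D_0$.

Call a sequence *exponential* if it has the form $\sum_ic_i\mu_i^m$ for all $m\ge1$, with finitely many nonzero $\mu_i$. Periodic sequences are exponential, and sums and products of exponential sequences are exponential.

For all $m\geq1$, the Green function $Q_T^G$ relative to $F^m$ is the trace of $F^m$ on the stalks of one fixed complex on the unipotent variety. This is due to Lusztig [Lu90a] and, for arbitrary $p$ and $q$, to Shoji [Sh95, Theorem 5.5]. Pull this complex back to $\{g\in D_0:t^{-1}g^2\text{ is unipotent}\}$. The Grothendieck trace formula shows that $|G^{F^m}|a_m$ is exponential.

The sequence $|T^{F^m}|b_m$ is a sum of point counts weighted by signs periodic in $m$, so it too is exponential. Hence $|G^{F^m}||T^{F^m}|(a_m-b_m)$ is exponential. It vanishes for large $m$, so by Vandermonde it vanishes for $m=1$. ∎

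**Corollary 4.2.** *If $Z(G)$ is connected and $E\ne\emptyset$, then for every uniform unipotent function $f$ on $H^F$,*
$$\nu_{D,\lambda}(\chi_{s,f})=\lambda(h)\omega_s(h^2)\,\nu_E(f).$$

*Proof.* Let $(T,\theta)$ be dual to $(T^*,s)$. For $x\in I(T,\theta)$, equation (3) gives
$$e(\Phi^{-x})\,e(\Phi^x\setminus\Phi_\theta)=e(\Phi)e(\Phi_\theta)\,e(\Phi_\theta^{-x})=\varepsilon_G\varepsilon_H\,e(\Phi_\theta^{-x}).$$
So by (6) and Proposition 3.1,
$$\varepsilon_G\varepsilon_H\,\nu_{D,\lambda}(R_T^G\theta)=\lambda(h)\omega_s(h^2)\sum_{x\in I(T,\theta)}e(\Phi_\theta^{-x}).$$
Under duality the condition $\lambda\cdot\theta\cdot(\theta\circ x)=1$ becomes $zs\,x(s)=1$. So $I(T,\theta)$ becomes the set of $x\in(N_E(T^*)/T^*)^F$ with $x^2=1$. By Theorem 4.1 for $(H,E)$, the last sum is $\nu_E(R_{T^*}^H1)$. Now use (J1). ∎

## 5. Proof of Theorem B

We first check the assertion made about case IV. Suppose $\tau K\ne K$ and $K$ is not of type $A$. By $(*)$, the factors $K$ and $\tau K$ come from the same simple factor of $G^*$. The diagram of a semisimple centraliser in that factor is a proper subdiagram of its extended Dynkin diagram. In exceptional types and in type $D_4$, such a subdiagram has at most one component not of type $A$.

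So $K$ is classical and comes from $G_c^*$. If $K$ has type $D_4$, the ambient root system is classical of rank at least $8$. Its automorphisms are signed permutations, which cannot induce triality on $K$.

In case IV, $\tau$ acts on $K^{F^d}$ as the Frobenius map $F_1=\tau F^{d/2}$, and $F_1^2=F^d$. By the above, $F_1=\gamma F_0$, where $F_0$ is a split Frobenius map and $\gamma$ is a graph automorphism with $\gamma^2=1$. Hence $K^{F^d}=K^{F_0^2}$ is split.

The vanishing statement in Theorem B follows from (1), so assume $\psi^\tau=\bar\psi$. By (U1) and Lemma 2.1 we may replace $(H,E)$ by $(H_{\rm ad},H_{\rm ad}\tau)$. In particular, $\nu_E(\psi)$ depends only on the outer class of $E$. Indicators multiply over direct products, so we treat one orbit of factors. Write $\nu_a$ for the indicator twisted by an automorphism $a$.

*Case I* is (U2).

*Case III.* The group is $\Gamma\times\Gamma$ with the factors exchanged, and $\nu_\tau(\psi_1\otimes\psi_2)=\langle\psi_1,\bar\psi_2\rangle=1$.

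*Case II, type $D_n$.* All irreducible characters of $O^\pm_{2n}(q)$ are orthogonal [Go85, Vi18]. An extension of $\psi$ to this group has indicator $(\nu(\psi)+\nu_\tau(\psi))/2$. So $\nu_\tau(\psi)=1$.

*Case II, types $A_n$ and $E_6$.* Here $W\tau=-W$. By (6) and (3),
$$\nu_\tau(R_T1)=\sum_{y\in W(T)^F,\ y^2=1}e(\Phi^y)=e(\Phi)\,\nu(R_T1)=\nu(\mathcal DR_T1),$$
where $\mathcal D$ is Alvis–Curtis duality. So $\nu_\tau=\nu\circ\mathcal D$ on uniform unipotent functions.

For unipotent $\rho$, the function $\delta(\rho)\mathcal D\rho$ is an irreducible character in the Harish-Chandra series of $\rho$. By (U2), $\nu(\mathcal D\rho)$ is $1$ for real $\rho$ and $0$ otherwise. The unipotent part $\sum_\rho\rho(1)\rho$ of the regular character is uniform. Hence
$$\sum_\rho\rho(1)\nu_\tau(\rho)=\sum_{\rho\text{ real}}\rho(1).$$
Since $\tau$ fixes each $\rho$, only real $\rho$ contribute on the left. So each of them has $\nu_\tau(\rho)=1$.

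*Case IV.* Let $F_0$ define an $\mathbb F_{q_0}$-structure, and write $\psi$ for $\psi_K$. By (U3), realise $\psi$ as a multiplicity-one summand $V$ of $IH^j(\bar X_w)$. The variety $\bar X_w$ is $F_0$-stable. So is $V$, because $F_0$ fixes $\psi$.

Poincaré duality and hard Lefschetz, for the anticanonical class of the flag variety, give a nondegenerate invariant form on $IH^j$ with $\langle F_0v,F_0v'\rangle=q_0^j\langle v,v'\rangle$. Its restriction to $V$ is nondegenerate because $\psi$ is real, and symmetric by (U2).

The form $B(v,v')=\langle v,F_0v'\rangle$ on $V$ satisfies $B(gv,F_0(g)v')=B(v,v')$. Also
$$B(v',v)=q_0^{-j}\langle F_0v',F_0^2v\rangle=\mathrm{fr}(\psi)\,B(v,v').$$
Thus $\nu_{F_0}(\psi)=\mathrm{fr}(\psi)$.

If $\gamma\ne1$, then $\psi$ is also $\gamma$-invariant. By Lemma 2.1 we may compute on the finite simple group $S$. By (U1), $\psi|_S$ extends to $S\rtimes\langle\gamma,F_0\rangle$. The group $\langle\gamma,F_0\rangle$ rescales the $S$-invariant symmetric form by a linear character. The value of this character at $a$ is the symmetry sign of $\langle v,av'\rangle$, which is $\nu_a(\psi)$. So $\nu_{\gamma F_0}(\psi)=\nu_\gamma(\psi)\nu_{F_0}(\psi)=\mathrm{fr}(\psi)$, by case II. ∎

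## 6. Proofs of Theorems A and C

### Proof of Theorem A

We use induction on the semisimple rank. By (1) and (J2), the two sides vanish for the same $\psi$. So assume $E\neq\emptyset$.

Put $\eta=\lambda(h)\omega_s(h^2)$. Since $\lambda\omega_s\omega_s^h=1$ on $Z(G)^F$, evaluation at $h^2$ gives $\eta=\pm1$. Call $\psi$ *bad* if the theorem fails for it. By Theorem B, this means that $\nu_E(\psi)=\kappa(\psi)$ while $\nu_{D,\lambda}(\chi_{s,\psi})=-\eta\kappa(\psi)$. Consequently, for $f=\sum c_\psi\psi$,
$$\nu_{D,\lambda}(\chi_{s,f})=\eta\,\nu_E(f)\quad\Longrightarrow\quad\sum_{\psi\text{ bad}}c_\psi\kappa(\psi)=0.\tag{8}$$

Put $H_c=(H\cap G_c^*)^\circ$ and $H_e=(H\cap G_e^*)^\circ$. Write $\psi=\psi_c\otimes\psi_e$ accordingly.

*Step 1: if $\psi_c$ is not cuspidal, then $\psi$ is not bad.* Let $(M_c,\pi_c)$ be the cuspidal support of $\psi_c$, and let $A$ be the maximal split central torus of $M_c$. Put
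$$L^*=C_{G^*}(A),\qquad M=H\cap L^*,\qquad\pi=\pi_c\otimes\psi_e.$$
The dual $L$ of $L^*$ is a proper split Levi of $G$. It contains $G_e$ and has connected centre.

The character $\chi^L_{s,\pi}$ satisfies the hypothesis of Lemma 2.2 with $N=G_e$. Indeed, suppose it occurs in a character induced from a split Levi $L_1\supset G_e$ of $L$. We may assume $s\in L_1^*$. Then (J3) and the cuspidality of $\pi_c$ give $M\subset L_1^*$, and the choice of $A$ gives $L_1^*=L^*$.

Let $f=R_M^H\pi$. By (J3), and Lemma 2.2 for $G$ and for $H$ (with $N=H_e$),
$$\nu_{D,\lambda}(\chi_{s,f})=\sum_C\nu_{C,\lambda}(\chi^L_{s,\pi}),\qquad\nu_E(f)=\sum_{C'}\nu_{C'}(\pi).\tag{9}$$
Here $C\subset N_D(L)$ and $C'\subset N_E(M)$ are $F$-stable cosets with $C^2=L$ and $C'^2=M$.

We match the two sums. Duality of Weyl groups takes $C$ to a coset $C^*$ of $L^*$ in $N_{D^*}(L^*)$. If $C^*$ meets $E$, then $C^*\cap E$ is one of the cosets $C'$. Every $C'$ arises exactly once in this way, because it normalises $A$ and hence $L^*$.

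Each pair $(L,C)$ satisfies $(*)$, since a Levi subgroup of a simple group has at most one factor not of type $A$. Recall from §5 that indicators of unipotent characters depend only on the outer class. So by induction, $\nu_{C,\lambda}(\chi^L_{s,\pi})$ is $0$ if $C^*\cap E=\emptyset$, and is $\eta_C\,\nu_{C'}(\pi)$ if $C^*\cap E=C'$. Here $\eta_C$ is the central sign for $(L,C)$.

We claim that $\eta_C=\eta$. Choose an $F$-stable maximal torus $T^*$ in an $F$-stable Borel subgroup of $M$. The element of $N_{C'}(T^*)/T^*$ preserving this Borel subgroup is $F$-fixed and has square $1$. Dually we obtain $T\subset L$ and $x\in I(T,\theta)$, represented by some $n\in C^F$. Proposition 3.1, applied to $G$ and to $L$, gives
$$\eta\,e(\Phi^x\setminus\Phi_\theta)=\lambda(n)\theta(n^2)=\eta_C\,e(\Phi_L^x\setminus\Phi_\theta).$$
Since $L$ is a split Levi, every symmetric orbit lies in $\Phi_L$. This proves the claim.

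By (9), $f$ now satisfies the hypothesis of (8). Its coefficients are nonnegative, $c_\psi>0$, and $\kappa$ is constant on its constituents. So $\psi$ is not bad.

*Step 2: the remaining characters.* Start with the unipotent part $\sum_\psi\psi(1)\psi$ of the regular character of $H^F$. Apply Alvis–Curtis duality on each factor of case I. The result $f=\sum c_\psi\psi$ is uniform, so by Corollary 4.2 it satisfies the hypothesis of (8).

Every $c_\psi$ is nonzero, with sign $\prod_{\rm I}\delta(\psi_K)$. Therefore $c_\psi\kappa(\psi)$ has sign $\prod_{\rm IV}\mathrm{fr}(\psi_K)$. Factors of type $A$ contribute $1$ to this product. The other factors of case IV lie in $H_c$ and are split classical, so each has at most one cuspidal unipotent character.

By Step 1, $\psi_c$ is cuspidal for every bad $\psi$. Hence all terms of the sum in (8) are nonzero and have the same sign. The sum is zero, so there are no bad characters. ∎

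### Proof of Theorem C

The restriction of $\tilde\chi$ to $G^F$ is multiplicity free [Lu88]. Its number $r$ of constituents equals the number of $\lambda\in\mathrm{Irr}(\tilde G^F/G^F)$ with $\lambda\tilde\chi=\tilde\chi$. Thus $|\Lambda|$ is $0$ or $r$.

The constituents are conjugate under $\tilde G^F$, so they have the same indicator. Orthogonality for the abelian group $\tilde G^F/G^F$ gives
$$r\,\nu(\chi)=\frac1{|G^F|}\sum_{g\in G^F}\tilde\chi(g^2)=\sum_{\lambda\in\mathrm{Irr}(\tilde G^F/G^F)}\nu_\lambda(\tilde\chi)=\sum_{\lambda\in\Lambda}\nu_\lambda(\tilde\chi).\qquad∎$$

## 7. Consequences

### Unitary groups

The irreducible characters $\chi_\mu$ of $U_n(q)$ are labelled by partition-valued functions $\mu$ on $\overline{\mathbb F}_q^\times$ with $\mu(a^{-q})=\mu(a)$ and $\sum_a|\mu(a)|=n$. Here $s$ has eigenvalue $a$ with multiplicity $|\mu(a)|$, and $\mu(a)$ labels the corresponding component of $\psi$.

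Let $\Omega=\{c:c^{q+1}=1\}$, and put
$$\Omega_\mu=\{c\in\Omega:\mu(c/a)=\mu(a)\text{ for all }a\}.$$
For $c\in\Omega_\mu$, let $k_c$ be the sum of the sizes of the 2-cores of the partitions $\mu(a)$ with $a^2=c$. Define
$$\epsilon_c=\begin{cases}(-1)^{\lfloor k_c/2\rfloor}&\text{if $c$ is a square in }\Omega,\\ (-1)^{n/2-|\mu(\sqrt c)|}&\text{otherwise.}\end{cases}$$

**Corollary 7.1.** *For all $n$ and $q$, the character $\chi_\mu$ is real exactly when $1\in\Omega_\mu$, and then*
$$\nu(\chi_\mu)=(-1)^{\lfloor k_1/2\rfloor}.$$
*Each irreducible constituent of $\chi_\mu|_{SU_n(q)}$ has indicator $|\Omega_\mu|^{-1}\sum_{c\in\Omega_\mu}\epsilon_c$, or $0$ if $\Omega_\mu=\emptyset$.*

*Proof.* Duality gives a perfect pairing on $\Omega$. The scalar $z=c^{-1}$ corresponds to $\lambda=\langle c^{-1},\det(\cdot)\rangle$, and $\omega_s=\langle\det s,\cdot\rangle$. We have $\nu_\lambda(\chi_\mu)\neq0$ exactly when $c\in\Omega_\mu$. It suffices to show that the value is then $\epsilon_c$.

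The coset $E$ exchanges the eigenspaces for $a$ and $c/a$. Those with $a^2\ne c$ fall under cases III and IV in type $A$, and contribute $1$. Those with $a^2=c$ fall under case I.

If $n$ is odd or $q$ is even, we may take $h^2=1$. Otherwise take $h=\mathrm{diag}(b,-b,\dots,b,-b)$ with $b^{q+1}=-1$, for the antidiagonal Hermitian form. Then $b^2$ is a nonsquare in $\Omega$.

If $c$ is a square, a linear twist reduces us to $c=1$. Let $k_\pm$ be the size of the 2-core of $\mu(\pm1)$, with $k_-=0$ for even $q$. Then $n\equiv k_++k_-\pmod 2$ and $\det s=(-1)^{k_-}$. So in all cases $\omega_s(h^2)=(-1)^{k_+k_-}$. The result follows from
$$k_+k_-+\lfloor k_+/2\rfloor+\lfloor k_-/2\rfloor\equiv\lfloor(k_++k_-)/2\rfloor\pmod2.$$

If $c$ is a nonsquare, then $q$ is odd and $a\mapsto a^{-q}$ exchanges $\pm\sqrt c$. These eigenvalues give a factor $GL_m(q^2)$ with $m=|\mu(\sqrt c)|$, on which $\delta=1$. Also $n$ is even and $\det s=(-1)^mc^{n/2}$. Hence
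$$\lambda(h)\omega_s(h^2)=\langle c^{-1},(-b^2)^{n/2}\rangle\,\langle(-1)^mc^{n/2},b^2\rangle=(-1)^{n/2-m}.\qquad∎$$

### Groups whose Weyl group contains $-1$

Let $2\rho^\vee$ be the sum of the positive coroots.

**Corollary 7.2.** *Let $G$ be semisimple with $-1\in W$. Every real $\chi\in\mathrm{Irr}(G^F)$ satisfies*
$$\nu(\chi)=\chi(2\rho^\vee(-1))/\chi(1).$$

This is the same rule as for compact connected Lie groups. It applies to all isogeny types of $B_n$, $C_n$, $D_{2m}$, $G_2$, $F_4$, $E_7$ and $E_8$, including the spin groups and $E_7(q)_{\rm sc}$.

*Proof.* Let $\chi$ lie under $\tilde\chi=\chi_{s,\psi}$. Since $\chi$ is real, $\psi^\tau=\bar\psi$ for the automorphism $\tau$ attached to some element of $\Lambda$. By §5, $\tau$ preserves each exceptional factor of $H$. By (U1), $\psi$ is therefore real.

The map $t\mapsto t\,w_0(t)$ on $\tilde T_0$ is trivial on $T_0$ and has central image. It induces a homomorphism $N:\tilde G/G\to Z(\tilde G)$. Take $\lambda=(\omega_s\circ N)^{-1}$. Then $E$ contains an element acting as $-1$ on all roots.

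So only cases I and II occur, and $\tau$ fixes $\psi$. Case I occurs only for factors whose Weyl group contains $-1$. By (U2) and Theorem B, $\nu_E(\psi)=1$. Thus
$$\nu_\lambda(\tilde\chi)=\omega_s(h\,w_0(h)^{-1})=\omega_s(2\rho^\vee(-1)),$$
because $h\in Z(\tilde G)\cdot2\rho^\vee(\sqrt{-1})$. Now apply Theorem C. ∎

### Sums of character degrees

Suppose $Z(G)$ is connected. Let $\iota$ be the involution with $\iota(t)=w_0(t)^{-1}$ on $T_0$ and $\iota(u_\alpha(c))=u_{-w_0\alpha}(-c)$ for simple $\alpha$.

**Corollary 7.3.** *We have $\nu_\iota(\chi_{s,\psi})=1$ if $\psi$ is real, and $0$ otherwise. So the degrees of the $\chi_{s,\psi}$ with $\psi$ real sum to $\#\{g\in G^F:\iota(g)=g^{-1}\}$.*

*Proof.* Take $D=G\iota$ and $h=\iota$. Then $(*)$ holds, $h^2=1$, and $E$ contains an element inverting a maximal torus of $H$. As in the previous proof, $\tau$ fixes every $\psi$, and $\kappa(\psi)=1$ for real $\psi$. The last assertion is the twisted involution count of [KM90]. ∎

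This extends to all types the theorem of Gow, Klyachko and Macdonald that the character degrees of $GL_n(q)$ sum to the number of invertible symmetric matrices.

### Type $E_6$

**Corollary 7.4.** *The group $E_6(q)_{\rm ad}$ has no symplectic irreducible characters. The group ${}^2E_6(q)_{\rm ad}$ has exactly $q+\gcd(2,q-1)$.*

*Proof.* Here $h^2=1$, and case IV occurs only in type $A$. So a sign $-1$ requires a factor of case I and type ${}^2A_k$ or ${}^2E_6$.

The group $G^*$ is simply connected, so the class of $s$ corresponds to a point $v$ of the fundamental alcove. The class is real exactly when $\gamma=-w_0$ fixes $v$. The diagram $J$ of $H$ consists of the walls through $v$, and $\tau$ is $\gamma|_J$ composed with the opposition involution of $J$.

We therefore need a component of $J$ of type $A$ or $E_6$ that $\gamma$ preserves and acts on nontrivially. The only possibilities are $A_3$, $A_5$ and $E_6$. Partitions of $4$ have empty 2-core, so $A_3$ gives no sign. Hence $J$ contains the $\gamma$-stable $A_5$.

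This means that $v$ lies on the edge of the alcove along the coroot of the highest root. That edge is the alcove of the corresponding subgroup $SL_2$. So the relevant classes correspond to the $q$ semisimple classes of $SL_2(q)$. The $A_5$ subgroup is split for $E_6(q)$, which gives no sign, and unitary for ${}^2E_6(q)$.

In the unitary case, $\kappa(\psi)=-1$ exactly when $\psi$ has cuspidal support of type ${}^2A_5$. All these $\psi$ are real and $\tau$-fixed. There are two for $s=1$, two for $s=-1$ when $q$ is odd (where $J=A_5A_1$), and one for each other class. ∎
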